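\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tN}{\widetilde N}

\begin{document}

\title{\bf On the hyperbolic Dehn surgery space\\ of the figure-eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we classify the hyperbolic structures with Dehn surgery type singularities on the complement of the figure-eight knot. We prove that they are parametrized by the squared trace of the meridian, which takes every value outside $(-\infty,1]\cup[5,\infty)$. We then show that the hyperbolic Dehn surgery space is the exterior of an explicit closed curve, as predicted by the work of Thurston and Hodgson, and that the surgery coefficients determine the structure. Thurston's two ideal tetrahedra cover half of the parameter domain. On the other half we construct the structures from finite tetrahedra and ruled pieces whose vertices slide along the singular axes.
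\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Background and Preliminaries}
Hyperbolic Dehn surgery joins a cusped $3$-manifold to its fillings through incomplete hyperbolic metrics. Thurston \cite{Th} introduced it by working out the example of the figure-eight knot. Hodgson \cite{Ho} then studied how these metrics degenerate, and Hodgson and Kerckhoff \cite{HK1,HK2} developed their deformation theory. The full extent of the deformation space is much harder to find, even in Thurston's example. We find it here.

Let $N$ be a compact oriented $3$-manifold with torus boundary, whose interior $X$ has a complete hyperbolic metric of finite volume. Fix a basis $\mathfrak m,\mathfrak l$ of $\pi_1(\partial N)$. A hyperbolic metric on $X$ has a \emph{Dehn surgery type singularity} if its end is isometric to
\begin{equation}\label{tube}
(0,r_0)\times\CC/\Lambda,\qquad dr^2+\cosh^2r\,ds^2+\sinh^2r\,d\varphi^2,
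\end{equation}
where $Z=s+i\varphi$ is the coordinate on $\CC$ and $\Lambda$ is a lattice. Thus $(r,\varphi,s)$ develop to cylindrical coordinates about a geodesic, and we take them right-handed. The \emph{complex lengths} $\mu,\lambda\in\Lambda$ of $\mathfrak m,\mathfrak l$ are defined up to a common sign. So are the \emph{surgery coefficients} $(p,q)\in\RR^2$, given by
\begin{equation}\label{coeff}
p\mu+q\lambda=2\pi i.
\end{equation}
If $(p,q)=\frac{2\pi}{\Theta}(p_0,q_0)$ with $p_0,q_0$ coprime integers, the completion is the $(p_0,q_0)$-filling of $N$, with cone angle $\Theta$ along the core.

By a \emph{structure} we mean such a metric, or the complete metric, up to isometries homotopic to the identity. The complete structure has coefficient $\infty$. The \emph{hyperbolic Dehn surgery space} $\mathcal H\subset\RR^2\cup\{\infty\}$ is the set of coefficients of all structures. We do not require that a structure can be deformed to the complete one.

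Now let $X$ be the figure-eight knot complement, with its meridian and longitude. Thurston \cite[Chapter 4]{Th} obtained part of $\mathcal H$ from two positively oriented ideal tetrahedra. His region is bounded by the segments $q=\pm1$, $|p|\le4$, where the structures collapse, and by two curves, where one tetrahedron flattens but the volume stays positive. Hodgson \cite{Ho} followed the holonomy representations across these curves until their volume vanishes. This leads to a closed curve $\mathcal C$, symmetric in both coordinate axes. Its part in the first quadrant consists of
\begin{enumerate}
\item the segment from $(0,1)$ to $(4,1)$;
\item the segment of the line $p-2q=2$ from $(4,1)$ to $\big(\frac{5+\sqrt5}2,\frac{1+\sqrt5}4\big)$;
\item the arc from this point to $(3,0)$ given, for $0\le u<1$, by
\begin{equation}\label{arc}
(p,q)=\frac{2\pi\,(\tau,1)}{\tau\theta-\vartheta},
\end{equation}
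where
\[
\theta=2\arccos\frac{\sqrt u}2,\quad \vartheta=4\arccos\frac{\sqrt{u(5-u)}}2,\quad \tau=\frac{2(5-2u)}{\sqrt{(1-u)(5-u)}}.
\]
\end{enumerate}
The expected answer to the following problem is yes; see Cooper, Hodgson and Kerckhoff \cite[Chapter 5]{CHK}.\\[8pt]
\noindent\textbf{Boundary Problem:} \emph{Is the hyperbolic Dehn surgery space of the figure-eight knot exactly the exterior of $\mathcal C$?}\\[8pt]
Hilden, Lozano and Montesinos \cite{HLM} constructed the cone-manifolds on the axis $q=0$, $p>3$; see also Mednykh and Rasskazov \cite{MR}. Structures near collapsed limits were produced by Hodgson \cite{Ho}, Porti \cite{Po}, Heusener, Porti and Su\'arez \cite{HPS}, and Danciger \cite{Da}. Dowty \cite{Do} described holonomy representations by the complex distances between lifts of the singular axis, and we use this description below. To our knowledge, the problem has remained open.

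Knowing the representations is not enough. Along a path of structures the singular locus may run into itself while the volume stays positive, as in an example of Yoshida \cite{Y1}. Kojima's compactness and uniqueness theorems \cite{Ko} apply only to cone angles at most $\pi$.

\subsection{Main results}
Let $\rho$ be the holonomy of a structure. We call $u=\operatorname{tr}^2\rho(\mathfrak m)=2+2\cosh\mu$ its \emph{parameter}. Put
\[
\UU=\CC\setminus\big((-\infty,1]\cup[5,\infty)\big).
\]

\begin{theorem}\label{thm-u}
The parameter $u$ is a bijection from the set of structures on the figure-eight knot complement onto $\UU$.
\end{theorem}

This leads to the solution of the Boundary Problem.

\begin{theorem}\label{thm-space}
The hyperbolic Dehn surgery space of the figure-eight knot consists of $\infty$ and the unbounded component of $\RR^2\setminus\mathcal C$. Each of its points is the coefficient of exactly one structure.
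\end{theorem}

Every ray from the origin meets $\mathcal C$ once. So we obtain all hyperbolic cone structures on all fillings, with no restriction on the angle.

\begin{corollary}
For coprime integers $p,q$ there is a number $\Theta_{p,q}$ such that the $(p,q)$-filling has a hyperbolic cone structure of angle $\Theta>0$ along its core if and only if $\Theta<\Theta_{p,q}$. This structure is unique. We have $\Theta_{p,q}=2\pi|q|$ if $|p|\le4|q|$, and $\Theta_{p,q}=\pi(|p|-2|q|)$ if $4|q|\le|p|\le2\sqrt5\,|q|$. In the remaining cases $2\pi(|p|,|q|)/\Theta_{p,q}$ lies on the closure of the arc \eqref{arc}.
\end{corollary}

Thurston's tetrahedra give the parameters with $\Re u>5/2$. The main work is to construct structures for $\Re u\le5/2$. We keep the combinatorics of his triangulation, but put the vertices at finite points of the singular axes. Some faces then no longer match, and we fill the gaps by sliding their vertices along the axes. Two comparison inequalities show that one choice of slides is positively oriented for all parameters at once.

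Uniqueness comes from the following fact, which holds for every $N$ as in Section 1.1.

\begin{theorem}\label{thm-hol}
Let $D_1,D_2$ be developing maps of two incomplete structures on $X$, equivariant under the same representation. Then there is an equivariant isometry $\Phi$ between the two universal covers with $D_2\circ\Phi=D_1$. The maps $D_i$ need not preserve orientation.
\end{theorem}

For cone structures, injectivity of the holonomy map was asked for by Yoshida \cite[Question 4.5]{Y2}. It fails for cone surfaces \cite{Mo}. Our existence proof, by contrast, depends on the symmetries of the figure-eight knot, and leaves the following open.

\begin{question}
Can the Dehn surgery space of every once-punctured torus bundle be found by sliding the vertices of its layered triangulation?
\end{question}

Section 2 collects the complex length functions and Thurston's structures. In Section 3 we study four geodesics and prove the comparison inequalities. In Section 4 we construct the remaining structures. Section 5 contains the proof of Theorem \ref{thm-hol}, and Section 6 the proofs of Theorems \ref{thm-u} and \ref{thm-space}. Three lemmas on convex sets are proved in the Appendix.

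\section{Complex lengths and Thurston's structures}
\subsection{The length functions}
Using principal square roots, define holomorphic functions $\mu,\lambda$ on $\UU\setminus[4,5)$ by
\begin{equation}\label{lengths}
\begin{aligned}
2\cosh\tfrac\mu2&=\sqrt u,& 2\sinh\tfrac\mu2&=i\sqrt{4-u},\\
2\cosh\tfrac\lambda4&=\sqrt u\sqrt{5-u},\qquad& 2\sinh\tfrac\lambda4&=\sqrt{u-1}\sqrt{4-u},
\end{aligned}
\end{equation}
with $\mu\in i(0,2\pi/3)$ and $\lambda>0$ on $(1,4)$. Both tend to $0$ at $u=4$ and change sign across $(4,5)$, so $\pm(\mu,\lambda)$ is defined on $\UU$. Also $\mu(\bar u)=-\overline{\mu(u)}$ and $\lambda(\bar u)=\overline{\lambda(u)}$. We say that $u$ is \emph{realized} if some structure has complex lengths $\pm\mu(u)$ and $\pm\lambda(u)$. The complete structure realizes $u=4$.

Write $\mu=t+i\theta$ and $L=\Re\lambda$. Since $2\cosh\mu=u-2$, we have $0<\theta<\pi$ on $\UU\setminus[4,5)$, and $t$ has the sign of $\Im u$. The identity $|\cosh z|^2+|\sinh z|^2=\cosh(2\Re z)$ gives
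\begin{equation}\label{ellipse}
\begin{aligned}
4\cosh(L/2)&=|u(5-u)|+|(u-1)(4-u)|,\\
4\cosh 2t&=|u-2|^2+|u(4-u)|.
\end{aligned}
\end{equation}

\subsection{Thurston's ideal tetrahedra}
We recall the following from \cite[Chapter 4]{Th}. Every solution of $z_1(1-z_1)z_2(1-z_2)=1$ with $\Im z_1,\Im z_2>0$ gives a structure. Its complex lengths are the logarithms of $z_2(1-z_1)$ and $z_1^2(1-z_1)^2$ that vanish at the complete structure.

\begin{proposition}\label{prop-thurston}
Every $u\in\UU$ with $\Re u>5/2$ is realized.
\end{proposition}
\begin{proof}
The solutions correspond bijectively to the values $E=z_1(1-z_1)$ outside $(-\infty,\frac14]\cup[4,\infty)$. We have $u=\frac52-2(z_1-\frac12)(z_2-\frac12)$, and hence
\[
(u-\tfrac52)^2=\tfrac{17}4-E-E^{-1}.
\]
The right side ranges over the complement of $(-\infty,0]\cup[\frac{25}4,\infty)$. Since $u=4$ at $E=1$, the parameter ranges over $\UU\cap\{\Re u>5/2\}$. Finally $E+E^{-1}=2\cosh(\lambda/2)$, so the complex lengths are those of \eqref{lengths}.
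\end{proof}

\subsection{The remaining parameters}
The figure-eight knot is amphichiral, and the mirror image of a structure realizing $u$ realizes $\bar u$. So it remains to realize the connected set
\[
\mathcal R=\{u\in\UU:\ \Re u\le5/2,\ \Im u\ge0\}.
\]
Until the end of Section 4, we assume $u\in\mathcal R$. Put
\[
w=\tfrac12\big(\sqrt{5-u}+i\sqrt{u-1}\big),\qquad\zeta=w^2,\qquad\nu=\arg w,\qquad\chi=\arg(1+\zeta).
\]
Then $u=3-\zeta-\zeta^{-1}$. So $\zeta$ is never real, has positive real part, and
\begin{equation}\label{ranges}
|w|\le1,\qquad 0<\chi\le\nu<\pi/4.
\end{equation}
Define
\[
\Delta_+=\frac\lambda4+\frac\mu2=A+i\psi_+,\qquad \Delta_-=\frac\lambda4-\frac\mu2=B-i\psi_-,\qquad h=\frac t2.
\]
Thus $A=B+2h$ and $\theta=\psi_++\psi_-$. From \eqref{lengths},
\begin{equation}\label{coshdelta}
2\cosh\Delta_+=w+w^{-1}-w^{-3},\qquad2\cosh\Delta_-=w+w^{-1}-w^3.
\end{equation}

\begin{lemma}\label{lem-basic}
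On $\mathcal R$ we have $0<\psi_+<\pi$, $0<\psi_-<\pi/2$ and $0\le h<B$.
\end{lemma}
\begin{proof}
By \eqref{ranges}, \eqref{coshdelta} and $\sin3\nu>\sin\nu$, we have $\Im\cosh\Delta_+>0>\Im\cosh\Delta_-$ and $2\Re\cosh\Delta_->\sqrt2-1$. For real $u$ we have $A=B>0$ and $\psi_\pm=\theta/2$. By continuity, $A,B>0$ and the bounds on $\psi_\pm$ hold on $\mathcal R$.

The function $4(B-h)=L-4t$ is harmonic. By \eqref{ellipse} it extends continuously to $\overline{\mathcal R}$ and tends to $0$ at infinity. On $[0,5/2]$ we have $t=0$ and $L\ge0$, with $L>0$ for $u>1$. For $u<0$ the first line of \eqref{ellipse} exceeds the second by $-2u$. For $\Re u=5/2$ the first line equals $|u|^2+|4-u|^2=2|u-2|^2+8$, while the second is at most $2|u-2|^2+4$. The maximum principle gives $L>4t$ on $\mathcal R$.
\end{proof}

\section{A configuration of four geodesics}
\subsection{The Gram matrix}
We use the following standard facts; see \cite{Fe,Do}. Oriented geodesics of $\HH$ correspond to vectors $x\in\CC^3$ with $x\cdot x=1$, and $\mathrm{Isom}^+(\HH)$ acts as $SO(3,\CC)$. The product of two such vectors is $\cosh d$, where $d=\delta+i\omega$ is the complex distance of the geodesics. It is real exactly when they are coplanar.

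Let $\ell_i$ be pairwise non-coplanar oriented geodesics with vectors $x_i$ and complex distances $d_{ij}$, where $\Re d_{ij}>0$. In cylindrical coordinates about $\ell_i$, let $Z_{ij}=s+i\varphi$ record the foot and the direction of the common perpendicular to $\ell_j$. The cosine law for right-angled hexagons reads
\begin{equation}\label{cosine}
x_j\cdot x_k=\cosh d_{ij}\cosh d_{ik}-\sinh d_{ij}\sinh d_{ik}\cosh(Z_{ik}-Z_{ij}).
\end{equation}

Call $01,12,23$ the \emph{$a$-edges} and $02,03,13$ the \emph{$b$-edges} of the tetrahedron $0123$. Put
\[
n=4-u=1+\zeta+\zeta^{-1},\qquad a=-1+\frac2{\zeta n},\qquad b=-1+\frac{2\zeta}n .
\]
We have $a=\cosh d_a$ and $b=\cosh d_b$, where
\[
\sinh d_a=\frac{-2i\sqrt{1+\zeta}}{wn},\qquad\sinh d_b=\frac{2i\sqrt{1+\zeta}}n.
\]
Then $\tanh(d_a/2)=-iw\sqrt{1+\zeta}$ and $\tanh(d_b/2)=i\sqrt{1+\zeta}/\zeta$. With
\[
\xi=2\nu+\chi,\qquad\eta=4\nu-\chi,
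\]
their arguments are $-(\pi-\xi)/2$ and $(\pi-\eta)/2$. By \eqref{ranges}, $0<\xi\le\eta<\pi$ and $\eta\le2\xi$. So $d_a,d_b$ have positive real parts, and $a,b$ are not real.

\begin{proposition}\label{prop-lines}
There are oriented geodesics $\ell_0,\dots,\ell_3$ with complex distance $d_a$ along the $a$-edges and $d_b$ along the $b$-edges, and cylindrical coordinates about them, such that
\begin{equation}\label{table}
\begin{gathered}
Z_{01}=Z_{13}=Z_{20}=Z_{32}=0,\\
Z_{02}=Z_{12}=Z_{21}=Z_{31}=\Delta_+,\qquad Z_{03}=Z_{10}=Z_{23}=Z_{30}=\Delta_-.
\end{gathered}
\end{equation}
Moreover, there are half-turns $\iota,R,R'$ with $\iota x_i=x_{3-i}$ and
\[
R(x_0,x_1,x_2)=-(x_2,x_1,x_0),\qquad R'(x_0,x_1,x_3)=-(x_1,x_0,x_3).
\]
\end{proposition}
\begin{proof}
The required Gram matrix commutes with $i\mapsto3-i$. Its symmetric and antisymmetric blocks have determinants
\[
(1+a)(1+b)-(a+b)^2=0,\qquad(1-a)(1-b)-(a-b)^2=4u(5-u)/n^2\ne0,
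\]
and so have ranks one and two. This gives the vectors $x_i\in\CC^3$ and the half-turn $\iota$. The Gram determinant of $x_0,x_1,x_3$ is
\begin{equation}\label{gram}
(1-a)(1+a-2b^2)=(1-a^2)\,\frac{u\zeta(1+\zeta)}{4-u}\ne0.
\end{equation}
That of $x_0,x_1,x_2$ is obtained by inverting $\zeta$. Hence $R$ and $R'$ are well-defined involutions in $SO(3,\CC)$.

By \eqref{cosine} and \eqref{coshdelta}, the differences $Z_{02}-Z_{01}$, $Z_{03}-Z_{01}$ and $Z_{02}-Z_{03}$ are $\pm\Delta_+$, $\pm\Delta_-$ and $\pm(\Delta_+-\Delta_-)$ modulo $2\pi i$. Since $\sinh\Delta_\pm\ne0$, the first two signs agree. Reversing all four geodesics if necessary, we make them positive. The half-turns $R,R'$ negate differences of $Z$-coordinates, and $\iota$ preserves them. This gives the rest of \eqref{table}.
\end{proof}

Let $v_j=v_j(s_j)$ be the point of $\ell_j$ with coordinate $s_j$. If $d_{ij}=\delta+i\omega$ and $\sigma=s_j-\Re Z_{ji}$, then $v_j$ has angle $\Im Z_{ij}+\arg(\cosh\sigma\sinh\delta-i\sinh\sigma\sin\omega)$ about $\ell_i$. Also $\sinh\delta+i\sin\omega$ has the argument of $\tanh(d_{ij}/2)$. So this angle is the real number
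\begin{equation}\label{angle}
\varphi_i(v_j)=\begin{cases}\Im Z_{ij}+\alpha(\sigma),& ij\text{ an $a$-edge},\\ \Im Z_{ij}-\beta(\sigma),&ij\text{ a $b$-edge},\end{cases}
\end{equation}
where
\[
\alpha(\sigma)=\arctan\big(\cot\tfrac\xi2\tanh\sigma\big),\qquad\beta(\sigma)=\arctan\big(\cot\tfrac\eta2\tanh\sigma\big).
\]
These functions are odd, strictly increasing, concave on $[0,\infty)$, and smaller than $\pi/2$.

\subsection{Two comparison inequalities}
\begin{lemma}[first comparison inequality]\label{lem-comp1}
For all $\sigma\ge0$ we have $\alpha(\sigma)<\psi_-+\beta(2\sigma)$.
\end{lemma}
\begin{proof}
With $y=e^{2\sigma}\ge1$ we have
\[
\alpha(\sigma)=\frac{\pi-\xi}2-\arctan\frac{\sin\xi}{y-\cos\xi},\qquad
\beta(2\sigma)=\frac{\pi-\eta}2-\arctan\frac{\sin\eta}{y^2-\cos\eta}.
\]
The first arctangent is at least the second if $y^2\sin\xi-y\sin\eta+\sin(\eta-\xi)\ge0$. This holds at $y=1$. The left side increases for $y\ge1$, because $\sin\eta\le(\eta/\xi)\sin\xi\le2\sin\xi$. Therefore $\alpha(\sigma)-\beta(2\sigma)\le(\eta-\xi)/2=\nu-\chi$.

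It remains to show $\psi_->\nu-\chi$. For real $u$ this holds because $\chi=\nu$. Suppose that equality holds somewhere in $\mathcal R$. Since $\arg(w+w^{-1})=\chi-\nu$, we get $e^{\Delta_-}=Y(w+w^{-1})$ with $Y>0$. Then \eqref{coshdelta} becomes
\[
(Y-1)\frac{(1+\zeta)^2}\zeta+\frac1Y+\zeta(1+\zeta)=0.
\]
Here $(1+\zeta)^2/\zeta=5-u$ has imaginary part at most $0$, and $\zeta(1+\zeta)$ has positive imaginary part. So $Y>1$. After division by $1+\zeta$, all three terms have positive real part. This is impossible.
\end{proof}

\begin{lemma}[second comparison inequality]\label{lem-comp2}
We have $2\beta(B)<\theta$.
\end{lemma}
\begin{proof}
For real $u$ we have $\eta=3\nu$ and $\tanh B=\tan\nu\tan\frac\theta2$, so the inequality holds. Suppose that equality holds somewhere in $\mathcal R$. By \eqref{angle},
\[
\varphi_3(v_1(B))-\varphi_3(v_0(0))=\theta-2\beta(B)=0.
\]
So $\ell_3$ is coplanar with the common perpendicular of $\ell_0$ and $\ell_1$, and the number $x_3\cdot(x_0\times x_1)/\sqrt{1-a^2}$ is real. By \eqref{gram} its square is $u\zeta(1+\zeta)/(4-u)$. But $\arg\frac u{4-u}\in[0,\pi)$ and $\arg(\zeta(1+\zeta))=\xi\in(0,\pi)$, so this square is not a nonnegative real number.
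\end{proof}

\section{Structures beyond the flat tetrahedra}
We regard points of $\HH$ as vectors in the hyperboloid model. Let $[\cdot,\cdot,\cdot,\cdot]$ be the determinant, positive on right-handed tetrahedra, and put $\dot v_i=dv_i/ds_i$. Cylindrical coordinates about $\ell_i$ show that
\begin{equation}\label{sign}
[v_i,v_j,v_k,\dot v_i]\ \text{ has the sign of }\ \sin\big(\varphi_i(v_k)-\varphi_i(v_j)\big).
\end{equation}
We call $\varphi_i(v_k)-\varphi_i(v_j)$ the \emph{turn} of the oriented triangle $v_iv_jv_k$ at $v_i$.

\subsection{A sliding triangle}
Move the triangle $v_0v_1v_3$ so that $(s_0,s_1,s_3)$ follows the polygonal path
\begin{equation}\label{path}
\begin{aligned}
(h,B+h,h)&\to(h,B+h,B)\to(-h,B-h,A)\\
&\to(-h,B-h,A+B-h).
\end{aligned}
\end{equation}
If $h=0$ the middle stage is omitted. By Lemma \ref{lem-basic}, $s_3$ increases strictly. The half-turn $R'$ acts by $(s_0,s_1,s_3)\mapsto(B-s_1,B-s_0,A+B-s_3)$, so it reverses the path. Throughout the motion, $s_0=\sigma$ and $s_1=B+\sigma$ with $|\sigma|\le h$. By \eqref{table} and \eqref{angle}, the turns at $v_0,v_1,v_3$ are
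\begin{align*}
\gamma_0&=-\psi_--\alpha(\sigma)-\beta(s_3-B),\\
\gamma_1&=-\psi_-+\alpha(\sigma)-\beta(A-s_3),\\
\gamma_3&=\theta-\beta(B+\sigma)-\beta(B-\sigma).
\end{align*}

\begin{lemma}\label{lem-slide}
Along \eqref{path}, all three turns lie in $(-\pi,\pi)$, and $\gamma_3>0$. In the first stage $\gamma_1<0$. In the middle stage $\gamma_0,\gamma_1<0$.
\end{lemma}
\begin{proof}
Concavity of $\beta$ and Lemma \ref{lem-comp2} give $0<\theta-2\beta(B)\le\gamma_3<\pi$.

In the middle stage $s_3=B+h-\sigma$. So $\gamma_1(\sigma)=-\psi_-+\alpha(\sigma)-\beta(h+\sigma)$ and $\gamma_0(\sigma)=\gamma_1(-\sigma)$, and it is enough to treat $0\le\sigma\le h$. Then $\gamma_0<0$ is clear, $\gamma_1<0$ follows from Lemma \ref{lem-comp1}, and $\gamma_1>-\pi$ follows from $\psi_-<\pi/2$.

At $\sigma=0$ we also have $\gamma_0>-\pi$. Suppose that $\gamma_0=-\pi$ for some $\sigma\in(0,h]$. Then the segment $v_1v_3$ meets $\ell_0$ at a point $v_0(\sigma')$. By \eqref{angle},
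\[
\gamma_1\equiv\alpha(\sigma)-\alpha(\sigma'),\qquad\gamma_3\equiv\beta(\sigma-B)-\beta(\sigma'-B)\pmod{2\pi}.
\]
Both right sides lie in $(-\pi,\pi)$ and have the same sign. This contradicts $-\pi<\gamma_1<0<\gamma_3<\pi$.

In the first stage $\sigma=h$ and $A-s_3\ge2h$, so $-\pi<\gamma_1<0$ as before. The turn $\gamma_0$ is less than $\pi/2$ and decreases to its value at the start of the middle stage. The last stage follows by symmetry.
\end{proof}

By \eqref{sign}, every vertex that moves is therefore moving to the positive side of the triangle $v_0v_1v_3$.

\subsection{The central tetrahedron}
Let $T_0$ be the tetrahedron $v_0v_1v_2v_3$ with
\[
(s_0,s_1,s_2,s_3)=(h,\,B+h,\,B+h,\,h).
\]
It is invariant under $\iota$, and its face $013$ is the initial triangle of \eqref{path}. Its face $012$ is invariant under $R$, which acts by $(s_0,s_1,s_2)\mapsto(A-s_2,A+B-s_1,A-s_0)$.

\begin{lemma}\label{lem-central}
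All turns of the faces of $T_0$ lie in $(-\pi,\pi)$, and $[v_0,v_1,v_2,v_3]>0$.
\end{lemma}
\begin{proof}
Consider the $R$-invariant triangles with $(s_0,s_1,s_2)=(y,B+h,A-y)$, where $h\le y\le A$. Their turns at $v_0$ and $v_2$ both equal $\varepsilon=\psi_+-\beta(A-y)-\alpha(h)$, and the turn at $v_1$ is $2\alpha(y)-\theta$. These lie in $(-\pi,\pi)$. Taking $y=h$, and using $\iota$ and Lemma \ref{lem-slide}, we get the first assertion.

Such a triangle is nondegenerate. Otherwise $v_1$ would be the midpoint of $v_0v_2$, and the turn there would be $\pi$ modulo $2\pi$. If $\varepsilon=0$, then $\ell_0$ and $\ell_2$ both lie in the plane of the triangle, which is impossible since $b$ is not real. As $\varepsilon=\psi_+$ for $h=0$ and $y=A$, continuity in $(u,y)$ gives $\varepsilon>0$ everywhere.

For the vertices of $T_0$ put $F_i=[v_1,v_2,v_3,\dot v_i]$ and $G_i=[v_0,v_1,v_3,\dot v_i]$. The Grassmann--Pl\"ucker relation gives
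\[
[v_0,v_1,v_2,v_3]\,[v_1,\dot v_1,v_3,\dot v_3]=F_1G_3-G_1F_3.
\]
The triangle $v_1v_2v_3$ has turn $-\varepsilon$ at $v_1$ and $v_3$, so $F_1,F_3<0$. Lemma \ref{lem-slide} gives $G_1<0<G_3$. Thus the right side is negative. The second factor on the left has the sign of $d\varphi_1(v_3)/ds_3$, which is negative by \eqref{angle}.
\end{proof}

\subsection{Assembling the pieces}
Thurston's ideal triangulation of $X$ has two tetrahedra $T,T'$. Their vertices can be labelled so that the faces of $T$ are glued to those of $T'$ by
\begin{equation}\label{gluing}
012\to123,\qquad123\to012,\qquad013\to103,\qquad023\to032.
\end{equation}
The oriented edges are identified in two cycles,
\begin{equation}\label{cycles}
\begin{gathered}
(\,T'01,\ T12,\ T'23\mid T32,\ T'21,\ T10\mid\,),\\
(\,T03\mid T'13,\ T02\mid T'03\mid T13,\ T'02\mid\,).
\end{gathered}
\end{equation}
A bar marks a passage through one of the faces $013$, $023$. We call these the $a$-edge and the $b$-edge of $X$.

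Attach the geodesics $\ell_i$ to the vertices of $T$, and the reversed geodesics to the vertices of $T'$. The four gluings \eqref{gluing} are realized on oriented geodesics by $\iota R$, $R\iota$, $R'$ and $\iota R'\iota$. The composition around an edge fixes two non-coplanar oriented geodesics, so it is the identity. We obtain a representation $\rho$ of $\pi_1(X)$ and an equivariant assignment of oriented geodesics to the ideal vertices of $\widetilde X$.

The link of an ideal vertex of $\widetilde X$ is combinatorially the equilateral triangulation of the plane. By \eqref{table}, each of its triangles has $Z$-coordinates $\pm(0,\Delta_+,\Delta_-)$ up to translation, with sign $+$ for $T$ and $-$ for $T'$. By \eqref{gluing}, these agree along common sides. So the coordinates form an affine image of the equilateral lattice. The sides with difference $\pm(\Delta_+-\Delta_-)$ close up on the cusp torus, by \eqref{cycles}, so they are meridians. In the equilateral picture, the longitude is perpendicular to the meridian and $2\sqrt3$ times as long. Hence, up to sign, $\mathfrak m$ and $\mathfrak l$ translate the coordinates by
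\begin{equation}\label{periods}
\Delta_+-\Delta_-=\mu,\qquad2(\Delta_++\Delta_-)=\lambda.
\end{equation}

We now define a $\rho$-equivariant map $D:\widetilde X\to\HH$ on three kinds of pieces. Simplices are mapped by barycentric coordinates in the hyperboloid model, and their vertices are always deleted.

\emph{Step 1: the tetrahedra.} Map $T$ and $T'$ to $T_0$. The first two gluings in \eqref{gluing} match, by the symmetries of $T_0$.

\emph{Step 2: the prisms.} Cut $X$ along the faces $013$ and $023$, and insert a prism (interval)$\,\times\,$(triangle) in each cut. Map the first prism by the sliding triangle \eqref{path}, and the second by its image under $\iota$. The ends match because $R'$ reverses the path.

To follow the sides of the prisms, record a segment $v_iv_j$ by its \emph{offset} $(s_i-\Re Z_{ij},\,s_j-\Re Z_{ji})$, with the opposite sign in $T'$. In the first cycle of \eqref{cycles}, the two groups have offsets $(-h,-h)$ and $(h,h)$. Both prisms sweep the segments with offsets $(\sigma,\sigma)$, $|\sigma|\le h$. So we glue them to each other along the strip (interval)$\,\times\,$($a$-edge). In the first and last stages this segment is stationary, and we collapse the corresponding parts of the strip to edges.

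\emph{Step 3: the $b$-edge.} Put $m=B-h>0$ and $M=B+h$. The four groups in the second cycle have offsets
\[
(-m,-m),\quad(-M,M),\quad(m,m),\quad(M,-M).
\]
The prism between the first two groups sweeps the offsets
\[
(-m,-m)\to(-m,0)\to(-M,2h)\to(-M,M).
\]
Apart from its endpoints, this simple arc lies in the open sector $\{(\sigma,\sigma'):|\sigma'|<-\sigma\}$. The other three arcs are its images under the group generated by the reflections in the two diagonals. So the four arcs bound a polygonal disc $\Pi$. Replace the $b$-edge by $\Pi\times(\text{open interval})$, and map each interval to the segment with the given offset.

These steps thicken two faces and an edge, and collapse disjoint arcs in a disc transverse to the other edge. They do not change the manifold $X$. The resulting decomposition has no vertices, and $D$ maps each of its edges to a geodesic segment between two axes.

\begin{lemma}\label{lem-orient}
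The map $D$ is a local homeomorphism away from the edges. Along each edge it is a cyclic branched covering of some degree $k\ge1$.
\end{lemma}
\begin{proof}
The tetrahedron $T_0$ is nondegenerate by Lemma \ref{lem-central}. On the first prism, at barycentric coordinates $c_i$, the Jacobian is a positive multiple of
\[
\sum_{i\in\{0,1,3\}}c_i\,s_i'\,[v_0,v_1,v_3,\dot v_i],
\]
where $s_i'$ is the velocity along \eqref{path}. By Lemma \ref{lem-slide} and \eqref{sign}, this is positive on the whole middle stage, and the other two stages sweep nondegenerate geodesic tetrahedra with the same sign. The piece of Step 3 is embedded, since $\ell_0$ and $\ell_3$ are not coplanar.

As $X$ is orientable, we need only compare orientations across enough faces to connect all the pieces. The half-turn $R$ exchanges the two sides of the face $012$, so $T$ and $T'$ agree. The triangle $v_0v_1v_3$ slides to its positive side, while $[v_0,v_1,v_3,v_2]<0$. So the first prism agrees with $T$, and by $\iota$ so does the second. In the first stage, the segment $v_0v_3$ sweeps a triangle in a half-plane bounded by $\ell_3$. The prism lies on the side of larger $\varphi_3$, because $\gamma_3\in(0,\pi)$. The disc $\Pi$ lies on the side of larger $s_0$, which by \eqref{angle} is the side of smaller $\varphi_3$. So the last piece agrees too.

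Thus adjacent pieces always lie on opposite sides of their common face. Around an edge they form wedges of positive angle that follow one another in the same direction.
\end{proof}

\begin{theorem}\label{thm-exist}
Every $u\in\UU$ is realized.
\end{theorem}
\begin{proof}
By Proposition \ref{prop-thurston} and amphichirality, we may assume $u\in\mathcal R$. Fix an ideal vertex of $\widetilde X$, with geodesic $\ell$. Each tetrahedron, triangle or segment used above that is incident to it is a cone from a point of $\ell$. The rays of these cones form a plane $\mathcal L$, on which $\pi_1(\partial N)$ acts with quotient a torus.

Formula \eqref{angle} assigns a real angle $\varphi$ to each ray that points to another vertex. By Lemmas \ref{lem-slide} and \ref{lem-central}, any two of these angles in one simplex differ by less than $\pi$. So no ray runs along $\ell$, and $\varphi$ extends to a continuous real function on $\mathcal L$.

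By compactness, for small $r>0$ each ray meets the cylinder of radius $r$ about $\ell$ exactly once. The coordinate $s+i\varphi$ of this point defines a map $\Psi_r:\mathcal L\to\CC$, equivariant under the translations \eqref{periods}. By Lemma \ref{lem-orient}, $\Psi_r$ is a local homeomorphism except at the edges, where it has local degree $k$. The Euclidean metric pulls back to a flat metric on the torus with cone angles $2\pi k\ge2\pi$. The Gauss--Bonnet formula forces $k=1$ at every edge.

Hence $D$ is a local homeomorphism and defines a hyperbolic metric on $X$. Each $\Psi_r$ is the developing map of a flat torus, and so is a homeomorphism. Therefore $\mu,\lambda$ generate a lattice $\Lambda$, and $(r,\Psi_r)$ identifies the end of $X$ with \eqref{tube}.
\end{proof}

\section{The holonomy determines the structure}
In this section $N$ is any manifold as in Section 1.1. Given an incomplete structure, we regard $\partial N$ as the torus $r=0$ in \eqref{tube}. The universal cover $\tN$ is contractible and its boundary components are planes. The developing map extends to $D:\tN\to\HH$ and sends each boundary plane onto a geodesic. For $\Omega\subset\HH$ write $\tN(\Omega)=D^{-1}(\Omega)$, and call its components the \emph{components over $\Omega$}.

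\subsection{Preimages of convex sets}
Let $\Omega$ be open and convex. A component over $\Omega$ is \emph{singular} if it meets $\partial\tN$, and \emph{regular} otherwise. By path lifting, a regular component maps isometrically onto $\Omega$. All points lie within a bounded distance of the boundary. So if $\Omega$ contains a half-space, then every component over it is singular.

Choose $\epsilon>0$ much smaller than $r_0$, and suppose that $\Omega$ has diameter at most $2\epsilon$. Then a regular component is relatively compact. A singular component is the full preimage of $\Omega$ in the collar of one boundary plane. It retracts, preserving $\varphi$, onto a line $\{r=0,\,s=s_0\}$. In particular all components over $\Omega$ are contractible, and a compact set meets only finitely many of them.

\begin{lemma}\label{lem-acyclic}
For every open convex $\Omega$ and every $k\ge1$, we have $H_k(\tN(\Omega))=0$.
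\end{lemma}
\begin{proof}
A $k$-cycle lies over a compact convex set $Q\subset\Omega$ and bounds over some large ball $\Omega_0$. Lemma \ref{lem-cuts} gives open convex sets $\Omega_0\supset\dots\supset\Omega_m\supset Q$ with $\Omega_m\subset\Omega$ and $\Omega_j=\Omega_{j+1}\cup U_j$, where $U_j$ is the intersection of $\Omega_j$ with an $\epsilon$-ball. By excision,
\[
H_{k+1}\big(\tN(\Omega_j),\tN(\Omega_{j+1})\big)=H_{k+1}\big(\tN(U_j),\tN(U_j\cap\Omega_{j+1})\big)=0.
\]
So the cycle bounds over $\Omega_m$.
\end{proof}

By the Mayer--Vietoris sequence, if $\Omega$, $\Omega'$ and $\Omega\cup\Omega'$ are open and convex, then
\begin{equation}\label{MV}
H_0(\tN(\Omega\cap\Omega'))\to H_0(\tN(\Omega))\oplus H_0(\tN(\Omega'))\quad\text{is injective}.
\end{equation}
The next proof follows the classical maximality argument for separating convex sets, due to Kakutani.

\begin{lemma}\label{lem-separate}
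Distinct components over an open convex set $\Omega$ remain distinct over some open half-space containing $\Omega$.
\end{lemma}
\begin{proof}
By Zorn's lemma there is a maximal open convex set $\Omega^*\supset\Omega$ over which they are distinct. It is not $\HH$. If it is not a half-space, Lemmas \ref{lem-spike} and \ref{lem-points} write it as the intersection of two larger open convex sets with convex union. The two components merge over each of these, which contradicts \eqref{MV}.
\end{proof}

\subsection{Components over half-spaces}
Now take $D_1,D_2$ as in Theorem \ref{thm-hol}. Corresponding boundary planes develop to the same geodesic, the axis of their stabilizer. Use the same coordinate $s$ on it. The real-linear map between the two lattices preserves $s$. It gives an equivariant identification $\partial\tN_1=\partial\tN_2$ under which $D_1=D_2$. Extend it to a continuous equivariant map $f:\tN_1\to\tN_2$. By cocompactness, $f$ is proper and $d(D_2\circ f,D_1)<C$ for a constant $C$.

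\begin{proposition}\label{prop-half}
Let $H$ be an open half-space. Two boundary points $y,y'$ lie in the same component of $\tN_1(H)$ if and only if they lie in the same component of $\tN_2(H)$.
\end{proposition}
\begin{proof}
Suppose that they are joined in $\tN_1(H)$. Translate $H$ slightly along a geodesic orthogonal to $\partial H$ to get closed half-spaces $Q\subsetneq Q'\subset H$, such that $y,y'$ are joined over the interior of $Q$. Say that an open convex set $\Omega\supset Q$ is \emph{good} if $y,y'$ are joined in $\tN_2(\Omega)\setminus K$ for every compact $K\subset\tN_2$ with $D_2(K)\cap Q=\emptyset$.

\emph{Step 1: the open $C$-neighbourhood $\Omega_0$ of $Q$ is good.} Consider the $3$-manifold $V=\tN_1(Q)\setminus\partial\tN_1$, whose boundary $W$ lies over $\partial Q$. Apply Lemma \ref{lem-acyclic} to both sides of $\partial Q$. The Mayer--Vietoris sequence gives $H_1(W)=0$, and then $H_2(V,W)=0$. By duality $H^1_c(V)=0$, so each component of $V$ has at most one end.

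The set $K_1=f^{-1}(K)\cap\tN_1(Q)$ is compact and misses $\partial\tN_1$, so it is a compact subset of $V$. Short arcs ending at $y$ and $y'$ are proper rays in the same component of $V$. Hence $y,y'$ are joined in $\tN_1(Q)\setminus K_1$. The image of this path under $f$ lies in $\tN_2(\Omega_0)\setminus K$.

\emph{Step 2: goodness survives a small cut.} We work in $\tN_2$. Let $\Omega\supset Q$, $U$ and $\Omega\cup U$ be open and convex, where $\operatorname{diam}U\le2\epsilon$ and $\overline U\cap Q=\emptyset$. Suppose that $\Omega\cup U$ is good. We show that $\Omega$ is good.

By the Mayer--Vietoris sequence and \eqref{MV}, there is a unique class $c_0\in H_0(\tN_2(\Omega\cap U))$ that maps to $y-y'$ over $\Omega$ and to $0$ over $U$. Given $K$, enlarge it to a compact set $K'$ by adding the closures of
\begin{itemize}
\item the regular components over $\Omega\cap U$ that meet $K$ or occur in $c_0$;
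\item a set $P\cap\{|\varphi|\le\varphi_0\}$ containing $P\cap K$, for each singular component $P$ over $U$ that meets $K$.
\end{itemize}
Then $D_2(K')$ misses $Q$, so $y,y'$ are joined over $\Omega\cup U$ outside $K'$. Hence there is a $0$-chain $c$ in $\tN_2(\Omega\cap U)\setminus K'$ that is homologous to $y-y'$ in $\tN_2(\Omega)\setminus K'$ and to $0$ in $\tN_2(U)\setminus K'$. It represents $c_0$.

Let $E$ be a component over $\Omega\cap U$ that meets the support of $c$. If $E$ is regular, then it misses $K$ and $c$ has total coefficient zero on it. If $E$ is singular, then $E=P\cap\tN_2(\Omega)$ for a singular component $P$ over $U$. When $P$ misses $K$, the total coefficient of $c$ on $E$ is again zero. When $P$ meets $K$, the total coefficient is zero on each of the two connected sets $E\cap\{\pm\varphi>\varphi_0\}$, and these miss $K$. In all cases $c|_E$ bounds in $E\setminus K$. So $y,y'$ are joined in $\tN_2(\Omega)\setminus K$.

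\emph{Step 3.} The set $\Omega_0\setminus Q'$ is bounded, by \eqref{cap}. Apply Lemma \ref{lem-cuts} to $\Omega_0$ and $Q'$, with $\epsilon<d(\partial Q,\partial Q')$. By Step 2 we reach a good set contained in $H$. The converse follows by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm-hol}}
\begin{definition}
Let $\Omega$ be open and convex. A component of $\tN_1(\Omega)$ \emph{matches} a component of $\tN_2(\Omega)$ if, for every open half-space $H\supset\Omega$, the components over $H$ containing them have the same boundary points.
\end{definition}

All components over half-spaces are singular. So by Lemma \ref{lem-separate}, a component has at most one match. Matching persists when $\Omega$ is enlarged. By Proposition \ref{prop-half}, components with a common boundary point match.

\begin{lemma}\label{lem-match}
Every component has a match.
\end{lemma}
\begin{proof}
Fix $x\in\tN_1$. Call an open convex set containing $D_1(x)$ \emph{bad} if the component of $x$ over it has no match. Suppose that $\Omega_0$ is bad. In the Klein model, choose bad sets $\Omega_j\supset\Omega_0$ whose Euclidean volumes tend to the supremum for such sets, and whose closures converge. Let $Q$ be the part of the limit in $\HH$.

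If $Q$ is an intersection of at most two half-spaces, then it contains a half-space. So $x$ is joined to a boundary point over the interior of $Q$, and hence over $\Omega_j$ for large $j$. Then $\Omega_j$ is not bad.

Otherwise take points $e_1,e_2,e_3\notin Q$ as in Lemma \ref{lem-points}. Fix a large $j$, and put $\Omega=\Omega_j$ and $U_i=\Omega[e_i]$ as in Lemma \ref{lem-spike}. The volumes of the $U_i$ exceed the supremum, so the component of $x$ over $U_i$ has a match $C_i$. The $U_i$ have pairwise intersections $\Omega$, and all their unions are convex. By uniqueness of matches, $C_i$ and $C_k$ lie in the same component over $U_i\cup U_k$.

Form a graph with a white vertex for each component of $\tN_2(\Omega)$ and a vertex of type $i$ for each component of $\tN_2(U_i)$, joined according to inclusion. A cycle in this graph gives three classes in $H_0(\tN_2(\Omega))$ with sum zero, the $i$-th of which dies over $U_i$. It then also dies over the union of the other two sets, and so vanishes by \eqref{MV}. Thus the graph is a forest.

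The path from $C_i$ to $C_k$ uses only white vertices and vertices of types $i,k$. So the median of $C_1,C_2,C_3$ is a white vertex $C_0$, and the path from $C_0$ to $C_i$ uses only white vertices and vertices of type $i$. A white vertex has just one neighbour of each type. Hence $C_0\subset C_i$ for all $i$.

An open half-space containing $\Omega$ contains some $e_i$, since its complement is convex. It therefore contains $U_i$. So $C_0$ matches the component of $x$ over $\Omega$, a contradiction.
\end{proof}

Let $x$ be an interior point of $\tN_1$, and let $\Omega$ be a ball about $D_1(x)$ so small that the component of $x$ is regular. Its match is regular too, by uniqueness of matches. Define $\Phi=D_2^{-1}\circ D_1$ between these two components. The local definitions agree and are equivariant. The symmetric construction gives the inverse map. This proves Theorem \ref{thm-hol}.\qed

\section{The Dehn surgery space}
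\subsection{Proof of Theorem \ref{thm-u}}
We use the known description of the representations of the figure-eight knot group \cite{Ri,CCGLS}. The group is generated by two conjugate meridians $g_1,g_2$, and all representations in $PSL_2(\CC)$ lift to $SL_2(\CC)$. For an irreducible representation, $y=\operatorname{tr}\rho(g_1g_2)$ satisfies
\begin{equation}\label{riley}
y^2-(u+1)y+2u-1=0,\qquad\operatorname{tr}\rho(\mathfrak l)=u^2-5u+2.
\end{equation}
So at most two conjugacy classes of irreducible representations in $PSL_2(\CC)$ have a given parameter $u$.

Consider an incomplete structure. Its holonomy is irreducible. Otherwise every axis would end at a common fixed point at infinity, and the unit vector field pointing to it would descend to $N$, tangent to $\partial N$. This field has divergence $-2$, which is impossible since the volume is finite. In particular $\rho(\mathfrak m)\ne1$, and so $u\ne4$.

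If $u\in[0,1]$, then both complex lengths are purely imaginary by \eqref{riley}, and do not generate a lattice. If $u<0$ or $u\ge5$, then $y$ is real, since the discriminant is $(u-1)(u-5)$. The axes of $\rho(g_1),\rho(g_2)$ have product $\pm(2y-u)/(u-4)$, so they lie in a plane. Both generators rotate by a multiple of $\pi$, and hence preserve this plane. The function $F=\sinh(\text{distance to the plane})$ then has a positive maximum on $N$. But $F''=F$ along geodesics, including the axes, which is a contradiction. Therefore $u\in\UU$.

By Theorem \ref{thm-exist}, there are structures $S_u$ and $S_{\bar u}$ realizing $u$ and $\bar u$. Develop the first preserving orientation and the second reversing it. Both holonomies then have parameter $u$. A homeomorphism of $X$ homotopic to the identity preserves orientation, so by Theorem \ref{thm-hol} these two holonomies are not conjugate in $PSL_2(\CC)$. They exhaust the two classes. The holonomy of the given structure is not conjugate to the second, for the same reason. So it is conjugate to the first, and Theorem \ref{thm-hol} shows that the structure is $S_u$. The complete structure is unique by Mostow--Prasad rigidity.\qed

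\subsection{Proof of Theorem \ref{thm-space}}
The ratio of the complex lengths of a structure is not real, and the sign of its imaginary part is fixed by the orientation of $\partial N$. Since $\UU\setminus\{4\}$ is connected, we may orient $\mathfrak l$ so that $S_u$ has complex lengths $\pm(\mu(u),\lambda(u))$ for every $u\ne4$. Then \eqref{coeff} defines a map to a sphere,
\[
\kappa:\UU\to(\RR^2\cup\{\infty\})/\pm1 .
\]
Differentiating \eqref{lengths}, we find that $\tau=d\lambda/d\mu$ satisfies
\begin{equation}\label{tau}
\tau^2(u-1)(u-5)=4(2u-5)^2.
\end{equation}

\begin{lemma}
The map $\kappa$ is a local homeomorphism.
\end{lemma}
\begin{proof}
Near $u=4$ this is part of Thurston's Dehn surgery theorem \cite{Th}. Elsewhere $\mu$ is a local coordinate and $\mu\,dp+\lambda\,dq=-(p+q\tau)\,d\mu$. So we need $p+q\tau\ne0$, and may assume that $\tau$ is real.

As an equation for $u$, \eqref{tau} has discriminant $16\tau^2(\tau^2-15)$. If $\tau^2\ge15$, then $u$ is real with $(u-1)(u-5)\ge0$, so $u\notin\UU$. Hence $|\tau|<4$ and
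\[
\Re u=\frac{40-3\tau^2}{16-\tau^2}\le\frac52.
\]
Lemma \ref{lem-basic} gives $L>4|t|$. Since $pt+qL=0$, we get $|p|>4|q|$, and so $p+q\tau\ne0$.
\end{proof}

Compactify $\UU$ to a closed disc by adding both sides of each slit and one point at infinity for each half-plane. We compute the limits of $(p,q)$ from the upper half-plane. Those from the lower half-plane differ by the sign of $q$.

\emph{Case 1: $u\ge5$.} Here $\mu=t>0$ and $\lambda=L-2\pi i$, with $0\le L<4t$ by \eqref{ellipse}. So $(p,q)=(L/t,-1)$ lies on the horizontal segment of $\mathcal C$. It equals $(0,-1)$ at $u=5$.

\emph{Case 2: $u\to\infty$.} Here $t\to\infty$, $\theta$ is bounded, and $e^{\lambda/2-2\mu}\to-1$. By Case 1, $\lambda-4\mu\to-2\pi i$. So $(p,q)\to(4,-1)$.

\emph{Case 3: $u<0$.} Here $\mu=t+\pi i$ and $\lambda=L+2\pi i$. So $p+2q=2$ and $-p/q=L/t$. We have $L>4t$ by \eqref{ellipse}, and $L\le2\sqrt5\,t$ because $\tau^2\le20$ by \eqref{tau}. Thus $(p,q)$ lies on the slanted segment of $\mathcal C$.

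\emph{Case 4: $0\le u\le1$.} Here $\mu=i\theta$ and $\lambda=i\vartheta$, with $\theta,\vartheta,\tau$ as in \eqref{arc}. Near such a point, one of $\mu,\lambda$ is a holomorphic function of the other that preserves the imaginary axis. At the endpoints we see this by using $\sqrt u$ and $\sqrt{u-1}$ as coordinates. So $t/L$ extends continuously, with value $1/\tau$. Hence $(p,q)$ tends to $2\pi(\tau,-1)/(\tau\theta-\vartheta)$, which is $(3,0)$ at $u=1$.

On $[0,1)$ the function $\tau$ increases strictly from $2\sqrt5$ to $\infty$, and $\tau\theta>2\pi\ge\vartheta$. So $\mathcal C$ meets each ray from the origin once, and is a Jordan curve. The four cases show that $\kappa$ extends continuously to the closed disc, and maps the boundary circle to $\mathcal C/\pm1$ with degree $\pm1$.

Since $\kappa$ is a local homeomorphism, the number of preimages is constant on each side of $\mathcal C/\pm1$, and the two numbers differ by one. The origin has no preimage. So each point outside the curve has exactly one preimage, and each point inside has none. As $\kappa$ is open, no point of $\UU$ maps to the curve. Together with Theorem \ref{thm-u}, this proves Theorem \ref{thm-space}.\qed

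\section{Appendix}
\subsection{Enlarging a convex set}
For an open convex set $\Omega\subset\HH$ and a point $e\notin\Omega$, let $\Omega[e]$ be the union of the half-open segments $[x,e)$ with $x\in\Omega$. It is open and convex.

\begin{lemma}\label{lem-spike}
If $e,e'\notin\Omega$ and the segment $[e,e']$ meets $\Omega$, then $\Omega[e]\cup\Omega[e']$ is convex and $\Omega[e]\cap\Omega[e']=\Omega$.
\end{lemma}
\begin{proof}
Work in the Klein model, and let $z=(1-k)e+ke'\in\Omega$. In a convex combination of $e$, $e'$ and a point of $\Omega$, we can use $z$ to eliminate $e$ or $e'$. This proves convexity. Now let $y=(1-s)x+se=(1-s')x'+s'e'$, with $x,x'\in\Omega$ and $0<s,s'<1$. Adding these expressions with weights $(1-k)/s$ and $k/s'$ shows that $y$ is a convex combination of $z,x,x'$.
\end{proof}

\begin{lemma}\label{lem-points}
Let $Q\subset\HH$ be closed and convex with nonempty interior. If $Q$ is not an intersection of fewer than $k$ half-spaces, there are $k$ points outside $Q$ such that the segment between any two meets the interior of $Q$.
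\end{lemma}
\begin{proof}
Boundary points with a unique supporting plane are dense in $\partial Q$, and $Q$ is the intersection of their supporting half-spaces. Choose $k$ such points with distinct planes. The segment between two of them meets the interior, since a supporting plane at its midpoint would support $Q$ at both ends. Now move the points slightly out of $Q$.
\end{proof}

\subsection{Shrinking a convex set by small cuts}
\begin{lemma}\label{lem-cuts}
Let $Q\ne\emptyset$ be closed and convex, let $\Omega_0$ be open and convex with $\Omega_0\setminus Q$ bounded, and let $\delta,\epsilon>0$. There are open convex sets $\Omega_0\supset\dots\supset\Omega_m\supset\Omega_0\cap Q$ such that $\Omega_m$ lies within distance $\delta$ of $Q$, and each $\Omega_j\setminus\Omega_{j+1}$ lies in an open $\epsilon$-ball centred outside $Q$.
\end{lemma}
\begin{proof}
Put $F=\sinh d(\cdot,Q)$. For $x\notin Q$, take the plane through $x$ orthogonal to the shortest segment from $x$ to $Q$, and let $H_x\supset Q$ be the open half-space that it bounds. Measuring distances from the supporting plane at the other end of this segment gives
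\begin{equation}\label{cap}
F(y)\ge F(x)\cosh d(x,y)\qquad\text{for }y\notin H_x.
\end{equation}
Put $k=(\cosh\epsilon)^{1/3}$, and suppose that $F\le M$ on $\Omega_0$, with $M>0$. The compact set $\overline{\Omega_0}\cap\{F\ge M/k\}$ is covered by the exteriors of finitely many half-spaces $H_x$ with $F(x)=M/k^2$. Intersect $\Omega_0$ with these half-spaces one at a time. By \eqref{cap}, each removed part lies in the $\epsilon$-ball about $x$. On the resulting set $F\le M/k$. Repeating this finitely many times proves the lemma.
\end{proof}

\end{document}
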